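\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HS}{\mathcal{HS}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Return to equilibrium for the mean-field Klein--Gordon equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
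In this paper, we show that the Gibbs state of the hyperbolic $O(N)$ linear sigma model at $N=\infty$ is asymptotically stable on $\RR^3$. The dynamics is Hamiltonian, with no damping, noise or cutoff. For every repulsive coupling, every initial law of small relative entropy converges to the Gibbs measure in total variation on bounded regions, and its second moments scatter in the Hilbert--Schmidt norm. The proof uses a closed formula for the dispersion relation, which shows that the Penrose condition holds exactly when the coupling exceeds $-8\pi$. For repulsive couplings, we also obtain global well-posedness for all laws of finite relative entropy.
\end{abstract}

\section{Introduction}

A classical scalar field on $\RR^3$ with infinitely many components is governed by the mean-field Klein--Gordon equation
\begin{equation}\label{KG}
\begin{cases}
\partial_t^2u+(1-\Delta)u+\lambda\,\EE[\wick{u^2}]\,u=0\\
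\operatorname{Law}(u,\partial_tu)_{\vert_{t=0}}=\nu
\end{cases}
\end{equation}
where $u(t)$ is a real random distribution and $\lambda\in\RR$. The Wick square is taken with respect to the Gaussian free field of covariance $(1-\Delta)^{-1}$. A field of mass $m>0$, temperature $T>0$ and coupling $\lambda_0$ reduces to \eqref{KG} by scaling, with $\lambda=\lambda_0T/m$.

Equation \eqref{KG} is the formal limit as $N\to\infty$ of the hyperbolic $O(N)$ linear sigma model
\begin{equation}\label{ON}
\partial_t^2u_j+(1-\Delta)u_j+\frac{\lambda}{N}\sum_{l=1}^N\wick{u_l^2u_j}=0,\qquad 1\le j\le N.
\end{equation}
Its Gibbs measure $\mu$ is the law under which $u$ is the Gaussian free field and $\partial_tu$ is an independent white noise. This law is stationary, since it is invariant under the linear flow and $\EE_\mu[\wick{u^2}]=0$. The problem of \textit{return to equilibrium} asks whether a law that is absolutely continuous with respect to $\mu$ converges to $\mu$ in every bounded region as $t\to\infty$.

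Convergence to an equilibrium distribution is known for linear Klein--Gordon equations \cite{DKKS}, and for a nonlinear system with finitely many degrees of freedom coupled to a linear field \cite{JP}. When the nonlinearity acts throughout space, the Gibbs measure is known to be invariant in many cases, including the cubic equation on $\mathbb T^3$ \cite{BDNY}, and to be ergodic on $\mathbb T^2$ once damping and noise are added \cite{Tolomeo}. We know of no result on return to equilibrium for the Hamiltonian dynamics of such a field.

The mean-field model is the standard setting in which physicists study relaxation by dephasing, see \cite{CHKM}. Its parabolic version on $\mathbb T^2$ was analyzed by Shen, Smith, Zhu and Zhu \cite{SSZZ}, and the large $N$ limit of the measure on $\mathbb T^3$ in \cite{SZZ}. The hyperbolic theory was initiated by Liu, Liu and Oh \cite{LLO}, who proved global well-posedness and the mean-field limit on $\mathbb T^2$, see also \cite{CLL}. Czernik \cite{Czernik} recently proved uniqueness of the invariant law of the damped and forced equation on $\mathbb T^2$, under a moment condition. These works do not treat the long time behavior of the Hamiltonian equation.

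The closest stability results concern the Hartree equation near translation-invariant states. They begin with Lewin and Sabin \cite{LS1,LS2}. Hilbert--Schmidt perturbations were considered in \cite{CHP}, the formulation by random fields in \cite{CdS,Hadama}, critical Sobolev spaces in \cite{Hadama,BHS}, and pointwise decay in \cite{You}. In these results the equilibrium has finite density. Here $\EE_\mu[u^2]=\infty$, the interaction is local, and the background responds both by Landau damping and by the creation of pairs of waves.

In this paper, we prove return to equilibrium for \eqref{KG} for all initial laws of small relative entropy, at every coupling $\lambda>-8\pi$. As in \cite{LS2,You}, the linearized equation for the density $\rho=\EE[\wick{u^2}]$ is solved by the Fourier--Laplace transform,
\[
\widetilde\rho(z,k)=\frac{\widetilde\rho^{\,0}(z,k)}{D(z,k)},\qquad D=1+\lambda\chi ,
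\]
where $\rho^0$ is the density of the free dynamics. The continuous spectrum at momentum $k$ has the gap $|k|<|\tau|<\sqrt{|k|^2+4}$, so undamped modes could appear at strong coupling. For compactly supported Hartree equilibria they do appear, according to the sign of $D$ at the edge of the spectrum \cite{You}. We show that
\begin{equation}\label{chi}
\chi(z,k)=\frac1{8\pi}\int_{-1}^1\frac{d\theta}{2+Z+i|k|\theta},\qquad Z=z\sqrt{1+\frac4{z^2+|k|^2}},
\end{equation}
with $\Re Z>0$ for $\Re z>0$. Hence $\Re\chi>0$, and $|D|\ge1$ for every $\lambda\ge0$.

The nonlinear analysis is carried out in the Hilbert--Schmidt class, which is the regularity that finite entropy provides. In this class the source term created by the background is not bounded at any fixed time. We absorb it into the linearized flow, which is an isometry for the quadratic part of the free energy. We then prove Strichartz estimates for that flow, using a normal form \cite{Shatah} for the pair creation term. The gain of half a derivative for the density and the use of Strichartz norms on integral kernels are due, for the Schr\"odinger equation, to Chen, Hong and Pavlovi\'c \cite{CHP}. The combination of the space $L^2_tH^{1/2}_x$ with the Christ--Kiselev lemma is taken from \cite{Hadama,BHS}, and the use of relative entropy for global existence from \cite{LS1}.

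\subsection{Equilibrium and perturbations}\label{subsec:eq}
Let $\omega=(1-\Delta)^{1/2}$, $\hh=L^2(\RR^3;\RR^2)$ and $w=(\omega u,\partial_tu)$. Under $\mu$, the field $w$ is a white noise. Its pairing with test functions therefore extends to an isometry $w_0:\hh\to L^2(\mu)$. We assume:
\begin{enumerate}
\item[\textbf{(H1)}] $\lambda>-8\pi$.
\item[\textbf{(H2)}] $\nu\ll\mu$, and $H(\nu|\mu):=\int\log\frac{d\nu}{d\mu}\,d\nu<\infty$.
\end{enumerate}
The law $\nu$ need not be Gaussian or centered. Examples are the translate of $\mu$ by any element of $H^1\times L^2$, and $\mu$ conditioned on any event of positive probability. Let $\HS$ be the real Hilbert space of symmetric Hilbert--Schmidt operators on $\hh$. The following standard consequence of (H2) is proved in Appendix \ref{sec:entropy}.

\begin{lemma}\label{lem:entropy}
Under (H2), there is $Q_0\in\HS$ such that $1+Q_0$ is positive and invertible, and
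\[
\EE_\nu[w_0(h)w_0(h')]=\langle h,(1+Q_0)h'\rangle,\qquad h,h'\in\hh .
\]
Moreover, $\|Q_0\|_{\HS}\le2\sqrt{H(\nu|\mu)}+4H(\nu|\mu)$.
\end{lemma}

For real functions $F,V$ on $\RR^3$, define the following operators on $\hh$:
\begin{equation}\label{def:ops}
A=\begin{pmatrix}0&\omega\\-\omega&0\end{pmatrix},\qquad
P_V=\begin{pmatrix}0&0\\-V\omega^{-1}&0\end{pmatrix},\qquad
BF=\begin{pmatrix}\omega^{-1}F\omega^{-1}&0\\0&0\end{pmatrix}.
\end{equation}
The operator $B^*B$ is the convolution with $(e^{-|x|}/4\pi|x|)^2$, and its symbol is
\begin{equation}\label{chi0}
\chi_0(k)=\frac{\arctan(|k|/2)}{4\pi|k|}\le\min\Big\{\frac1{8\pi},\frac1{8|k|}\Big\}.
\end{equation}
Thus $B:H^{-1/2}\to\HS$ and $B^*:\HS\to H^{1/2}$ are bounded. The density of $Q\in\HS$ is defined by $\rho_Q=B^*Q$.

If $w$ has second moment $1+Q$, then $\EE[\wick{u^2}]=\rho_Q$. Indeed, let $\eta_\delta$ denote convolution with an even mollifier. Then $\EE[(\eta_\delta u)^2]-\EE_\mu[(\eta_\delta u)^2]=B^*(\eta_\delta Q\eta_\delta)$, and this tends to $\rho_Q$ in $H^{1/2}$. Since $H^{1/2}\subset L^3$, the operator $P_V$ is compact for $V\in H^{1/2}$, and $\|P_V\|\lesssim\|V\|_{L^3}$.

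A \textit{solution} to \eqref{KG} on $[0,T)$ is a strongly continuous family of bounded linear maps $w(t):\hh\to L^2(\nu)$, with $w(0)=w_0$, such that:
\begin{itemize}
\item the second moment of $w(t)$ is $1+Q(t)$, with $Q\in C([0,T);\HS)$;
\item with $V=\lambda\rho_Q$, we have $\frac{d}{dt}w(t)h=w(t)(A+P_V)^*h$ for all $h\in H^1(\RR^3;\RR^2)$.
\end{itemize}
The second condition is the weak form of \eqref{KG}. We write $\nu_t$ for the law of $(u(t),\partial_tu(t))$ on $\mathcal S'\times\mathcal S'$, which exists by Minlos' theorem.

\subsection{Main results}
For a bounded open set $\Lambda\subset\RR^3$, let $\mathcal F_\Lambda$ be the $\sigma$-algebra generated by the pairings of $u$ and $\partial_tu$ with $C_c^\infty(\Lambda)$.

\begin{theorem}\label{thm:main}
Assume (H1) and (H2). There is $\varepsilon_0=\varepsilon_0(\lambda)>0$ such that, if
\[
\varepsilon:=\|Q_0\|_{\HS}\le\varepsilon_0,
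\]
then \eqref{KG} has a unique solution on $[0,\infty)$. Its density $\rho(t)=\EE[\wick{u(t)^2}]$ satisfies
\begin{equation}\label{main:density}
\|\rho\|_{L^2(\RR_+;\dot H^{1/2})}\lesssim\varepsilon,\qquad\lim_{t\to\infty}\|\rho(t)\|_{H^{1/2}}=0 .
\end{equation}
There is $Q_\infty\in\HS$ such that
\begin{equation}\label{main:scattering}
\lim_{t\to\infty}\|Q(t)-e^{tA}Q_\infty e^{-tA}\|_{\HS}=0 .
\end{equation}
Finally, for every bounded open set $\Lambda$,
\begin{equation}\label{main:return}
\lim_{t\to\infty}\ \sup_{\mathcal A\in\mathcal F_\Lambda}|\nu_t(\mathcal A)-\mu(\mathcal A)|=0 .
\end{equation}
For $0<|\lambda|\le1$, one can take $\varepsilon_0=c/|\lambda|$ with an absolute constant $c>0$.
\end{theorem}

By Lemma \ref{lem:entropy}, the theorem applies to every law of small relative entropy. No localization or additional regularity is assumed. Condition (H1) is the exact range of the Penrose condition, and the linearized equation has growing modes for $\lambda<-8\pi$, see Theorem \ref{thm:Penrose}. For repulsive couplings, global existence requires no smallness.

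\begin{theorem}\label{thm:global}
Let $\lambda\ge0$ and assume (H2). Then \eqref{KG} has a unique solution on $[0,\infty)$. The free energy
\begin{equation}\label{free-energy}
\mathcal E(Q)=\Tr\big(Q-\log(1+Q)\big)+\frac\lambda2\|\rho_Q\|_{L^2}^2
\end{equation}
is conserved, and $\sup_{t\ge0}\|Q(t)\|_{\HS}<\infty$.
\end{theorem}

We do not determine the long time behavior of large solutions. The massless case and the system \eqref{ON} at finite $N$ are not treated here either.

\subsection{Outline of the paper}
Section \ref{sec:free} contains the space-time estimates for the free flow of second moments. In Section \ref{sec:linear}, we introduce the dispersion relation and transfer these estimates to the linearized flow. In Section \ref{sec:nonlinear}, we solve the Cauchy problem, close the bootstrap argument, and prove both theorems. Formula \eqref{chi} is established in Appendix \ref{sec:Penrose}.

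\subsection{Notations}
We write $\langle k\rangle=(1+|k|^2)^{1/2}$, and
\[
\widehat F(k)=\int_{\RR^3}e^{-ik\cdot x}F(x)\,dx,\qquad
\widetilde F(z,k)=\int_0^\infty e^{-zt}\widehat F(t,k)\,dt .
\]
The inner product of $\HS$ is $\langle Q,R\rangle=\Tr QR$. Real spaces are complexified when transforms are taken. Implicit constants may depend on $\lambda$, but they are uniform for $|\lambda|\le1$.

\section{Free Klein--Gordon dynamics}\label{sec:free}

Let $S(t)=e^{tA}$, which is an orthogonal group on $\hh$. Second moments evolve freely under the orthogonal group $\cT(t)Q=S(t)QS(-t)$ on $\HS$, whose skew-adjoint generator is $\cL=[A,\cdot\,]$. Write $A=\omega J$ with $J$ a constant matrix, and set
\[
\Pi_\pm Q=\tfrac12(Q\pm JQJ).
\]
These are complementary orthogonal projections that commute with $\cT(t)$, and
\begin{equation}\label{PiB}
\Pi_\pm BF=\tfrac12\,\omega^{-1}F\omega^{-1}\diag(1,\mp1).
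\end{equation}
The projection $\Pi_-$ carries Landau damping, and $\Pi_+$ carries pair creation.

\begin{lemma}\label{lem:spectral}
The operator $B^*\cT(t)\Pi_\pm B$ is the Fourier multiplier with symbol $\int_\RR e^{it\tau}s_\pm(\tau,k)\,d\tau$, where $s_\pm\ge0$ is even in $\tau$. For $\kappa=|k|>0$ and $\tau>0$,
\begin{equation}\label{spm}
s_\pm(\tau,k)=\frac1{8\pi^2\kappa\tau}\log\left|\frac{\tau+\kappa\beta}{\tau-\kappa\beta}\right|,\qquad\beta=\sqrt{1+\frac4{\kappa^2-\tau^2}},
\end{equation}
on $\{\tau>\sqrt{\kappa^2+4}\}$ for $s_+$ and on $\{\tau<\kappa\}$ for $s_-$, and $s_\pm=0$ elsewhere. Moreover,
\begin{equation}\label{sbounds}
s_-\lesssim\kappa^{-1},\qquad\tau^2s_-\lesssim\kappa,\qquad s_+\lesssim\langle\kappa\rangle^{-1},\qquad\tau^2s_+\lesssim\langle\kappa\rangle .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{PiB}, the symbol equals
\[
\frac1{2(2\pi)^3}\int_{\RR^3}\frac{\cos\big(t(a\pm b)\big)}{a^2b^2}\,dp,\qquad a=\langle p\rangle,\quad b=\langle k-p\rangle .
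\]
Bipolar coordinates give $dp=2\pi\kappa^{-1}ab\,da\,db$. Put $\xi=a+b$ and $\eta=a-b$. The measure $dp/(a^2b^2)$ becomes
\[
\frac{4\pi}\kappa\,\frac{d\xi\,d\eta}{\xi^2-\eta^2}\qquad\text{on}\quad
\big\{\xi>\kappa>|\eta|,\ (\xi^2-\kappa^2)(\kappa^2-\eta^2)\ge4\kappa^2\big\},
\]
where the domain expresses the triangle inequalities for $|p|$, $|k-p|$ and $\kappa$. For $\xi=\tau$ the domain is $|\eta|\le\kappa\beta$, and for $\eta=\tau$ it is $\xi\ge\kappa\beta$. On the stated sets we therefore have
\[
s_+=\frac1{8\pi^2\kappa}\int_{-\kappa\beta}^{\kappa\beta}\frac{d\eta}{\tau^2-\eta^2},\qquad
s_-=\frac1{4\pi^2\kappa}\int_{\kappa\beta}^\infty\frac{d\xi}{\xi^2-\tau^2},
\]
which is \eqref{spm}.

Let $r=\sqrt{\kappa^2+4}$. We have $\artanh(\kappa/r)=\arsinh(\kappa/2)\le\kappa/2$, and $\artanh(\theta x)\le\theta\artanh x$ for $\theta,x\in[0,1)$. If $\tau<\kappa$, then $\kappa\beta\ge r$, so
\[
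s_-=\frac{\artanh(\tau/\kappa\beta)}{4\pi^2\kappa\tau}\le\frac{\artanh(\tau/r)}{4\pi^2\kappa\tau}\le\frac1{8\pi^2\kappa}.
\]
If $\tau>r$, then $\beta\le1$, so
\[
s_+=\frac{\artanh(\kappa\beta/\tau)}{4\pi^2\kappa\tau}\le\frac{\artanh(\kappa/\tau)}{4\pi^2\kappa\tau}\le\frac r{8\pi^2\tau^2}.
\]
These two bounds and the location of the supports give \eqref{sbounds}.
\end{proof}

Fix $\sigma=11/24$; all that matters is $5/12<\sigma<1/2$. Given an orthonormal basis $(e_j)$ of $\hh$, define
\[
\|Q\|_E=\Big\|\Big(\sum_j|\omega^{-\sigma}Qe_j|^2\Big)^{1/2}\Big\|_{L^3}\in[0,\infty].
\]
This is the $L^3_xL^2_y$ norm of the kernel of $\omega^{-\sigma}Q$. It does not depend on the basis, and it is lower semicontinuous on $\HS$ by Fatou's lemma. We will use the Strichartz estimate
\begin{equation}\label{Strichartz}
\|S(t)h\|_{L^4(\RR;L^3)}\lesssim\|h\|_{H^{5/12}},
\end{equation}
and the fact that $\|S(t)h\|_{L^\infty}\to0$ for Schwartz $h$, see \cite[Chapter 2]{NS}. Let $p_\Lambda$ be the orthogonal projection of $\hh$ onto the closure of
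\[
\hh_\Lambda=\{(\omega^{-1}\varphi,\psi):\varphi,\psi\in C_c^\infty(\Lambda)\}.
\]

\begin{proposition}\label{prop:free}
For $R\in\HS$, there hold
\begin{align}
\|B^*\cT(t)R\|_{L^2(\RR;\dot H^{1/2})}+\|\partial_tB^*\cT(t)R\|_{L^2(\RR;H^{-1/2})}&\lesssim\|R\|_{\HS},\label{free:density}\\
\|\cT(t)R\|_{L^4(\RR;E)}&\lesssim\|R\|_{\HS}.\label{free:Strichartz}
\end{align}
The map $\cL\Pi_-B:H^{1/2}\to\HS$ is bounded. For a compact interval $I$ and $F\in C(I;H^{1/2})$,
\begin{align}
\Big\|\int_I\cT(-t)\cL\Pi_-BF(t)\,dt\Big\|_{\HS}&\lesssim\|F\|_{L^2(I;\dot H^{1/2})},\label{free:Landau}\\
\Big\|\int_I\cT(-t)\Pi_+BF(t)\,dt\Big\|_{\HS}&\lesssim\|F\|_{L^2(I;H^{-1/2})},\label{free:pair}\\
\|\Pi_+BF(t)\|_E&\lesssim\|F(t)\|_{L^3}.\label{free:boundary}
\end{align}
Finally, for $R\in\HS$, $h\in\hh$ and bounded $\Lambda$,
\begin{equation}\label{free:decay}
\lim_{t\to\infty}\|B^*\cT(t)R\|_{H^{1/2}}=0,\qquad\lim_{t\to\infty}\|p_\Lambda S(t)h\|_\hh=0 .
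\end{equation}
\end{proposition}

\begin{proof}
Let $F$ be a Schwartz function of $(t,x)$, with space-time Fourier transform $\mathcal FF$. Expanding the square and using Lemma \ref{lem:spectral}, we get
\begin{equation}\label{TT}
\Big\|\int_\RR\cT(-t)\Pi_\pm BF(t)\,dt\Big\|_{\HS}^2=\frac1{(2\pi)^3}\iint s_\pm(\tau,k)\,|\mathcal FF(\tau,k)|^2\,d\tau\,dk .
\end{equation}
Apply this to $F$ and to $\partial_tF$. By \eqref{sbounds} and Plancherel's theorem,
\[
\Big\|\int\cT(-t)BF\,dt\Big\|_{\HS}\lesssim\|F\|_{L^2\dot H^{-1/2}},\qquad
\Big\|\int\cT(-t)B\partial_tF\,dt\Big\|_{\HS}\lesssim\|F\|_{L^2H^{1/2}},
\]
and \eqref{free:density} follows by duality.

Next, $\int\tau^2s_-\,d\tau\le\kappa^2\chi_0\lesssim\kappa$. By Lemma \ref{lem:spectral}, the quotients $t^{-1}(\cT(t)-1)\Pi_-B$ are thus uniformly bounded from $H^{1/2}$ to $\HS$, and so is $\cL\Pi_-B$. For Schwartz $F$, integration by parts gives
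\[
\int\cT(-t)\cL\Pi_-BF\,dt=\int\cT(-t)\Pi_-B\partial_tF\,dt .
\]
Hence \eqref{free:Landau} and \eqref{free:pair} follow from \eqref{TT} and \eqref{sbounds}, after approximating $\mathbf 1_IF$ in $L^1H^{1/2}\cap L^2H^{1/2}$.

Multiplication on the right by $S(-t)$ does not change the $E$ norm. Minkowski's inequality and \eqref{Strichartz} then give
\[
\|\cT(t)R\|_{L^4E}^2\le\sum_j\|\omega^{-\sigma}S(t)Re_j\|_{L^4L^3}^2\lesssim\sum_j\|Re_j\|_\hh^2,
\]
which is \eqref{free:Strichartz}.

Let $K\ge0$ be the convolution kernel of $\omega^{-1-\sigma}$, so that $K\in L^{6/5}$. For fixed $x$, the kernel of $\omega^{-1-\sigma}F\omega^{-1}$ is the function $\omega^{-1}[K(x-\cdot)F]$. By Sobolev's inequality, its $L^2$ norm is at most $C(K^{6/5}\star|F|^{6/5})^{5/6}(x)$. Young's inequality yields \eqref{free:boundary}.

By density, it suffices to prove \eqref{free:decay} for Schwartz $h$ and $R=h\otimes h$. Write $S(t)h=(\omega v,\partial_tv)$. Then $B^*\cT(t)R=v^2$, and $\|v^2\|_{H^1}\lesssim\|v\|_{L^\infty}\|v\|_{H^1}\to0$. If $\vartheta\in C_c^\infty$ equals one on $\Lambda$, then
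\[
\|p_\Lambda S(t)h\|_\hh^2\le\|\vartheta v\|_{H^1}^2+\|\vartheta\partial_tv\|_{L^2}^2\to0 .\qedhere
\]
\end{proof}

\section{Linear estimates}\label{sec:linear}

\subsection{Dispersion relation}
The second moment of a solution formally satisfies
\[
\partial_tQ=(A+P_V)(1+Q)+(1+Q)(A+P_V)^*,\qquad V=\lambda B^*Q .
\]
From \eqref{def:ops} we have $P_V+P_V^*=[A,BV]$. The equation thus reads
\begin{equation}\label{eq:Q}
\partial_tQ=\cL MQ+\cN(Q),\qquad M=1+\lambda BB^*,\qquad\cN(Q)=P_VQ+QP_V^* .
\end{equation}
It will be justified in Section \ref{subsec:Cauchy}. Set $\theta_\lambda=\min\{1,1+\lambda/8\pi\}$. Under (H1), the bound \eqref{chi0} shows that $M$ is bounded on $\HS$ and $M\ge\theta_\lambda>0$. Therefore $M^{1/2}\cL M^{1/2}$ is skew-adjoint. It follows that $\cL M$ generates a strongly continuous group $\cT_\lambda(t)$, which is orthogonal for the equivalent inner product $\langle\cdot,M\cdot\rangle$.

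For $\Re z>0$, $k\ne0$ and $s=s_++s_-$, define
\begin{equation}\label{def:D}
D(z,k)=1+\lambda\chi(z,k),\qquad\chi(z,k)=\int_\RR\frac{-i\tau}{z-i\tau}\,s(\tau,k)\,d\tau .
\end{equation}

\begin{proposition}\label{prop:dispersion}
Assume (H1). For $R\in\HS$, let $\rho(t)=B^*\cT_\lambda(t)R$ and $\rho^0(t)=B^*\cT(t)R$. Then $D(z,k)\widetilde\rho(z,k)=\widetilde\rho^{\,0}(z,k)$ for $\Re z>0$ and almost every $k$.
\end{proposition}

\begin{proof}
Let $X=(z-\cL M)^{-1}R$. Then $(z-\cL)MX=R+\lambda zBB^*X$. Applying $B^*(z-\cL)^{-1}$, we find
\[
\big(1+\lambda B^*B-\lambda zB^*(z-\cL)^{-1}B\big)B^*X=B^*(z-\cL)^{-1}R .
\]
The functions $B^*X$ and $B^*(z-\cL)^{-1}R$ are the Laplace transforms of $\rho$ and $\rho^0$. By Lemma \ref{lem:spectral}, the operator in parentheses has the symbol
\[
1+\lambda\int\Big(1-\frac z{z-i\tau}\Big)s\,d\tau=D .\qedhere
\]
\end{proof}

\subsection{Spectral stability}

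\begin{theorem}\label{thm:Penrose}
The function $\chi$ is given by \eqref{chi}, with the branch $\Re Z>0$. For $\lambda\in\RR$, the Penrose condition
\[
\inf_{k\ne0}\ \inf_{\Re z>0}|D(z,k)|>0
\]
holds if and only if $\lambda>-8\pi$, and in that case $|D|\ge\theta_\lambda$. If $\lambda<-8\pi$, then $D(\cdot,k)$ has a positive real zero for all small $k\ne0$.
\end{theorem}

The proof is deferred to Appendix \ref{sec:Penrose}.

\begin{remark}
By \eqref{chi}, the function $\chi$ vanishes at $z=\pm i|k|$, so $D=1$ at the lower edge of the gap whatever the coupling. This cancellation has a simple explanation, which goes back to Volkov \cite{Volkov}. A potential that depends only on $t-x_1$ changes the phase of each plane wave but not its modulus, and hence induces no density. Loop integrals such as \eqref{def:D} are familiar in classical thermal field theory, see for example \cite{AS}. We have not found \eqref{chi} in the literature, although it may be known there.
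\end{remark}

\subsection{Space-time bounds on the linearized flow}
We use the lemma of Christ and Kiselev \cite{CK} in the following form, and recall its proof.

\begin{lemma}\label{lem:CK}
Let $X$ be a Banach space, $K(t)$ a strongly continuous family of bounded operators on $X$, and $|\cdot|:X\to[0,\infty]$ a lower semicontinuous seminorm. Let $1\le p<q<\infty$, and suppose that
\[
\big\||K(t)x|\big\|_{L^q(a,b)}\le C_0\|x\|,\qquad x\in X .
\]
If $G:[a,b]\to X$ satisfies $\|G(t)-G(t')\|\le\|n\|_{L^p(t',t)}$ for all $t'\le t$, then
\[
\big\||K(t)G(t)|\big\|_{L^q(a,b)}\le C_0\big(\|G(a)\|+C_{p,q}\|n\|_{L^p(a,b)}\big).
\]
\end{lemma}

\begin{proof}
By homogeneity, we may assume $\|n\|_{L^p(a,b)}=1/2$. Put $\phi(t)=\int_a^t|n|^p<1$. Then $G=g\circ\phi$ with $\|g(y)-g(y')\|\le|y-y'|^{1/p}$. The step functions $G_j(t)=g(2^{-j}\lfloor2^j\phi(t)\rfloor)$ converge uniformly to $G$, and $G_0=G(a)$. The difference $G_{j+1}-G_j$ takes at most $2^j$ nonzero values, each of norm at most $2^{-j/p}$. Hence
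\[
\big\||K(G_{j+1}-G_j)|\big\|_{L^q}\le C_02^{j/q-j/p}.
\]
We sum in $j$ and apply Fatou's lemma.
\end{proof}

\begin{proposition}\label{prop:linear}
Assume (H1). For $R\in\HS$,
\begin{equation}\label{lin:bounds}
\|B^*\cT_\lambda(t)R\|_{L^2(\RR_+;\dot H^{1/2})}+\|\cT_\lambda(t)R\|_{L^4(\RR_+;E)}\lesssim\|R\|_{\HS}.
\end{equation}
Moreover, $\cT(-t)\cT_\lambda(t)R$ converges in $\HS$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $Y$ be $\dot H^{1/2}$ or $H^{-1/2}$. Apply Plancherel's theorem on the line $\Re z=\delta$ and let $\delta\to0$. Proposition \ref{prop:dispersion} and Theorem \ref{thm:Penrose} give
\begin{equation}\label{comparison}
\|B^*\cT_\lambda(t)R\|_{L^2(\RR_+;Y)}\le\theta_\lambda^{-1}\|B^*\cT(t)R\|_{L^2(\RR_+;Y)} .
\end{equation}
Together with \eqref{free:density}, this bounds the first term in \eqref{lin:bounds}.

For the remaining claims, we may assume by density that $R$ lies in the domain of $\cL M$. Let $Q(t)=\cT_\lambda(t)R$, $\rho=B^*Q$ and $V=\lambda\rho$. Then $Q\in C^1(\RR;\HS)$ and $V\in C^1(\RR;H^{1/2})$. We have
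\[
\partial_t\rho=B^*\cT_\lambda(t)\cL MR,\qquad B^*\cT(t)\cL MR=\partial_tB^*\cT(t)MR .
\]
Applying \eqref{comparison} to $\cL MR$ and \eqref{free:density} to $MR$, we obtain
\begin{equation}\label{lin:V}
\|V\|_{L^2\dot H^{1/2}}+\|\partial_tV\|_{L^2H^{-1/2}}+\|V\|_{L^\infty H^{1/2}}\lesssim\|R\|_{\HS},
\end{equation}
where the last term is controlled by the boundedness of $\cT_\lambda$.

Introduce the normal form
\[
Q^\sharp=Q+\Pi_+BV=MQ-\Pi_-BV .
\]
The second expression and Proposition \ref{prop:free} show that $Q^\sharp$ is continuous with values in the domain of $\cL$. It satisfies
\[
\partial_tQ^\sharp=\cL Q^\sharp+\cL\Pi_-BV+\Pi_+B\partial_tV .
\]
By \eqref{free:Landau} and \eqref{free:pair}, the profile $G(t)=\cT(-t)Q^\sharp(t)$ obeys
\begin{equation}\label{lin:increments}
\|G(t)-G(t')\|_{\HS}\lesssim\big\|\,\|V\|_{\dot H^{1/2}}+\|\partial_tV\|_{H^{-1/2}}\big\|_{L^2(t',t)} .
\end{equation}
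Lemma \ref{lem:CK} with $(p,q)=(2,4)$, together with \eqref{free:Strichartz} and \eqref{lin:V}, gives $\|Q^\sharp\|_{L^4E}\lesssim\|R\|_{\HS}$. By \eqref{free:boundary} and Sobolev's inequality,
\[
\|\Pi_+BV\|_{L^4E}\lesssim\|V\|_{L^2L^3}^{1/2}\|V\|_{L^\infty L^3}^{1/2}\lesssim\|R\|_{\HS}.
\]
This proves \eqref{lin:bounds}.

By \eqref{lin:increments}, the profile $G(t)$ converges as $t\to\infty$. Hence $B^*Q^\sharp(t)\to0$ in $H^{1/2}$ by \eqref{free:decay}. From \eqref{PiB} we have $B^*Q^\sharp=(1+\frac\lambda2B^*B)\rho$, and $1+\frac\lambda2\chi_0\ge\frac12$. Thus $\rho(t)\to0$ in $H^{1/2}$, and $Q^\sharp(t)-Q(t)\to0$ in $\HS$. So $\cT(-t)Q(t)$ has the same limit as $G(t)$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}

Throughout this section we assume (H1). We study \eqref{eq:Q} in the integral form
\begin{equation}\label{Duhamel}
Q(t)=\cT_\lambda(t)G(t),\qquad G(t)=Q_0+\int_0^t\cT_\lambda(-t')\cN(Q(t'))\,dt' ,
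\end{equation}
and measure solutions by
\[
\zeta(T)=\|\rho_Q\|_{L^2(0,T;\dot H^{1/2})}+\|Q\|_{L^4(0,T;E)} .
\]

\begin{proposition}\label{prop:bootstrap}
Let $Q\in C([0,T];\HS)$ solve \eqref{Duhamel}. Then $\zeta(T)<\infty$, and
\begin{align}
\|G(t)-G(t')\|_{\HS}&\le C|\lambda|\,\|\rho_Q\|_{L^2(t',t;\dot H^{1/2})}\|Q\|_{L^4(t',t;E)},\label{boot:profile}\\
\zeta(T)+\sup_{t\le T}\|Q(t)\|_{\HS}&\le C\|Q_0\|_{\HS}+C|\lambda|\,\zeta(T)^2,\label{boot:main}
\end{align}
for $0\le t'\le t\le T$. The constant $C$ is independent of $T$, and uniform for $|\lambda|\le1$.
\end{proposition}

\subsection{The Cauchy problem}\label{subsec:Cauchy}
Since $\|P_V\|\lesssim\|V\|_{H^{1/2}}\lesssim\|Q\|_{\HS}$, the map $\cN$ is a bounded quadratic map on $\HS$. By contraction, \eqref{Duhamel} has a unique maximal solution in $C([0,T_*);\HS)$, and $\|Q(t)\|_{\HS}$ is unbounded if $T_*<\infty$. The upper left block of $\cN(Q)$ vanishes. Hence
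\begin{equation}\label{MN}
B^*\cN(Q)=0,\qquad M\cN(Q)=\cN(Q).
\end{equation}

For $V\in C([0,T);H^{1/2})$, the operator $S(-t)P_{V(t)}S(t)$ is norm continuous in $t$, because $P_V$ is compact. Let $W$ solve $\partial_tW=S(-t)P_VS(t)W$ with $W(0)=1$, and set $U(t)=S(t)W(t)$. This is the invertible propagator of $A+P_V$.

\begin{lemma}\label{lem:equivalence}
Let $Q\in C([0,T);\HS)$, $Q(0)=Q_0$ and $V=\lambda\rho_Q$. Then $Q$ solves \eqref{Duhamel} if and only if
\begin{equation}\label{conjugation}
1+Q(t)=U(t)(1+Q_0)U(t)^* .
\end{equation}
Under (H2), equation \eqref{KG} has exactly one solution on $[0,T)$ for each $T\le T_*$, namely $w(t)=w_0U(t)^*$, and its second moment is given by \eqref{Duhamel}.
\end{lemma}

\begin{proof}
By uniqueness for linear differential equations in operator norm, \eqref{conjugation} is equivalent to
\begin{equation}\label{profile}
\frac d{dt}\cT(-t)Q=S(-t)\big(P_V(1+Q)+(1+Q)P_V^*\big)S(t).
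\end{equation}
Let $\mathcal D$ be the span of the operators $h\otimes h$ with $h\in H^1$. It is dense in $\HS$, contained in the domain of $\cL$ and invariant under $\cT$, so it is a core for $\cL$. For $R\in\mathcal D$, we have $\Tr R(P_V+P_V^*)=-\langle\cL R,BV\rangle$. Therefore \eqref{profile} is equivalent to
\[
\frac d{dt}\langle R,Q\rangle=-\langle\cL R,MQ\rangle+\langle R,\cN(Q)\rangle
\]
for all $R\in\mathcal D$, and hence for all $R$ in the domain of $\cL$. The adjoint of $\cL M$ is $-M\cL$, with that domain. By \cite{Ball}, a continuous function solves an inhomogeneous linear evolution equation weakly against the domain of the adjoint generator if and only if it satisfies Duhamel's formula. This proves the first claim.

If $w$ solves \eqref{KG}, then $w(t)S(t)=w_0+\int_0^tw(t')P_{V(t')}^*S(t')\,dt'$ strongly. Gronwall's lemma gives $w(t)=w_0U(t)^*$. Thus \eqref{conjugation} holds, and $Q$, $V$ and $w$ are uniquely determined. Conversely, if $Q$ solves \eqref{Duhamel}, then $w_0U(t)^*$ has second moment $1+Q(t)$ by \eqref{conjugation}, and it solves \eqref{KG}.
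\end{proof}

\subsection{Nonlinear estimates on the source term}

\begin{lemma}\label{lem:trilinear}
For $V\in H^{1/2}$ and $f,g\in L^2(\RR^3;\ell^2)$,
\begin{equation}\label{trilinear}
\Big|\int V\,\langle\omega^{-1}f,g\rangle_{\ell^2}\,dx\Big|\lesssim\|V\|_{\dot H^{1/2}}\|\omega^{-\sigma}f\|_{L^3(\ell^2)}\|\omega^{-\sigma}g\|_{L^3(\ell^2)} .
\end{equation}
In particular, for $Q,R\in\HS$,
\begin{equation}\label{source}
|\langle R,\cN(Q)\rangle|\lesssim|\lambda|\,\|\rho_Q\|_{\dot H^{1/2}}\|Q\|_E\|R\|_E .
\end{equation}
\end{lemma}

\begin{proof}
Normalize the three norms in \eqref{trilinear} to one. Let $(\Delta_j)_{j\ge0}$ be an inhomogeneous Littlewood--Paley decomposition, and put $f_j=\Delta_j\omega^{-1}f$ and $g_l=\Delta_lg$. Young's inequality, which is valid for $\ell^2$-valued functions, gives
\[
\|f_j\|_{L^3}\lesssim2^{(\sigma-1)j},\qquad\|f_j\|_{L^6}\lesssim2^{(\sigma-1/2)j},\qquad\|g_l\|_{L^3}\lesssim2^{\sigma l}.
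\]
For $l\le j+3$, we put all three factors in $L^3$. These terms contribute at most
\[
C\sum_j\sum_{l\le j+3}2^{(\sigma-1)j+\sigma l}\lesssim\sum_j2^{(2\sigma-1)j}.
\]
For $l>j+3$, the spectrum of $\langle f_j,g_l\rangle_{\ell^2}$ lies in $\{|k|\ge2^{l-2}\}$. The part of $V$ with spectrum in this set has $L^2$ norm at most $C2^{-l/2}$. H\"older's inequality in $L^2\times L^6\times L^3$ bounds these terms by $C\sum_{j,l}2^{(\sigma-1/2)(j+l)}$. Both sums are finite because $\sigma<1/2$.

Finally,
\[
\langle R,\cN(Q)\rangle=2\sum_j\langle Re_j,P_VQe_j\rangle=-2\int V\sum_j\omega^{-1}(Qe_j)_1\,(Re_j)_2\,dx,
\]
so \eqref{source} follows from \eqref{trilinear}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bootstrap}}
The profile $G$ is Lipschitz on $[0,T]$. Hence $\zeta(T)<\infty$, by \eqref{lin:bounds} and Lemma \ref{lem:CK} with $p=1$.

Let $R\in\HS$. The group $\cT_\lambda$ is orthogonal for $\langle\cdot,M\cdot\rangle$, so \eqref{MN} gives
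\[
\langle MR,G(t)-G(t')\rangle=\int_{t'}^t\langle\cT_\lambda(y)R,\cN(Q(y))\rangle\,dy .
\]
We apply \eqref{source}, H\"older's inequality and the $L^4E$ bound in \eqref{lin:bounds}. Since $M$ is invertible, we obtain
\[
\|G(t)-G(t')\|_{\HS}\lesssim\|n\|_{L^{4/3}(t',t)},\qquad n=|\lambda|\,\|\rho_Q\|_{\dot H^{1/2}}\|Q\|_E .
\]
H\"older's inequality now yields \eqref{boot:profile}, and with it the bound on $\sup_t\|Q(t)\|_{\HS}$. It remains to apply Lemma \ref{lem:CK} with $K=\cT_\lambda$ and $p=4/3$. We take $q=2$ for the seminorm $\|B^*\cdot\|_{\dot H^{1/2}}$ and $q=4$ for $\|\cdot\|_E$. Since $\|n\|_{L^{4/3}(0,T)}\le|\lambda|\zeta(T)^2$, this proves \eqref{boot:main}. \qed

\subsection{Proof of Theorem \ref{thm:global}}
By \eqref{conjugation}, the operator $1+Q(t)$ is positive and invertible for $t<T_*$. Write
\[
\mathcal E(Q)=\tfrac12\langle Q,MQ\rangle+\Tr g(Q),\qquad g(q)=q-\log(1+q)-\tfrac12q^2 .
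\]
Since $\langle Q,MQ\rangle=\langle G,MG\rangle$, we get from \eqref{MN} that
\[
\frac12\frac d{dt}\langle Q,MQ\rangle=\langle Q,\cN(Q)\rangle=\Tr Q^2(P_V+P_V^*).
\]
The functional $\Tr g$ is $C^1$ on the open convex set $\{Q\in\HS:\inf\operatorname{spec}Q>-1\}$. Its gradient $g'(Q)=-Q^2(1+Q)^{-1}$ is continuous with values in the trace class. The path $\cT(-t)Q(t)$ is continuous in $\HS$, and it is $C^1$ in operator norm by \eqref{profile}. The chain rule therefore applies, and
\[
\frac d{dt}\Tr g(Q)=\Tr g'(Q)\big(P_V(1+Q)+(1+Q)P_V^*\big)=-\Tr Q^2(P_V+P_V^*).
\]
Thus $\mathcal E$ is conserved.

For $q>-1$, we have $q-\log(1+q)\ge q^2/(2+2|q|)$. Hence $e=\Tr(Q-\log(1+Q))$ satisfies $\|Q\|_{\HS}^2\le2e(1+\|Q\|_{\HS})$, which gives
\begin{equation}\label{coercive}
\|Q\|_{\HS}\le\sqrt{2e}+2e .
\end{equation}
For $\lambda\ge0$ we have $e\le\mathcal E(Q_0)<\infty$. So $Q(t)$ is bounded and $T_*=\infty$, and Lemma \ref{lem:equivalence} concludes the proof. \qed

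\subsection{Proof of Theorem \ref{thm:main}}
The function $\zeta$ is continuous on $[0,T_*)$ and $\zeta(0)=0$. If $8C^2|\lambda|\varepsilon\le1$, then \eqref{boot:main} and a continuity argument give $\zeta(T)\le2C\varepsilon$ and $\|Q(T)\|_{\HS}\le2C\varepsilon$ for all $T<T_*$. Hence $T_*=\infty$, and the first bound in \eqref{main:density} holds. This also gives the stated choice of $\varepsilon_0$.

By \eqref{boot:profile}, the profile $G(t)$ has a limit $G_\infty$ in $\HS$. Then $Q(t)-\cT_\lambda(t)G_\infty\to0$, and Proposition \ref{prop:linear} yields \eqref{main:scattering}. The limit in \eqref{main:density} follows from \eqref{main:scattering} and \eqref{free:decay}.

To prove \eqref{main:return}, we first show that $W(t)$ converges strongly. Let $h\in\hh$ and $y(t)=U(t)h$. By duality, \eqref{trilinear} and \eqref{Strichartz},
\[
\|W(t)h-W(t')h\|_\hh\lesssim\big\|\,\|V\|_{\dot H^{1/2}}\|\omega^{-\sigma}y\|_{L^3}\big\|_{L^{4/3}(t',t)} .
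\]
The quantity $Y=\|\omega^{-\sigma}y\|_{L^4(T_0,T;L^3)}$ is finite by Lemma \ref{lem:CK} with $p=1$. The same lemma with $p=4/3$ gives
\[
Y\lesssim\|y(T_0)\|_\hh+\|V\|_{L^2(T_0,\infty;\dot H^{1/2})}\,Y .
\]
For large $T_0$, the last term can be absorbed, so $Y$ is bounded uniformly in $T$. Hence $W(t)h$ converges. By the uniform boundedness principle, $\sup_t\|U(t)\|<\infty$. By \eqref{free:decay}, $p_\Lambda U(t)\to0$ strongly.

If a bounded family of operators tends strongly to zero, its product with a fixed Hilbert--Schmidt operator on the right tends to zero in the Hilbert--Schmidt norm. Using \eqref{conjugation} and \eqref{main:scattering}, we conclude that
\begin{equation}\label{localcov}
p_\Lambda\big(U(t)U(t)^*-1\big)p_\Lambda=p_\Lambda Q(t)p_\Lambda-p_\Lambda U(t)Q_0U(t)^*p_\Lambda\longrightarrow0\quad\text{in }\HS .
\end{equation}

Let $f=d\nu/d\mu$ and $\eta>0$. Choose $n$ and a bounded function $F$ such that $f_n=F(w_0(e_1),\dots,w_0(e_n))$ satisfies $\|f-f_n\|_{L^1(\mu)}\le\eta$. Consider a cylinder event
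\[
\mathcal A=\{(w(h_1),\dots,w(h_m))\in\mathcal B\},
\]
where $h_1,\dots,h_m\in\hh_\Lambda$ are orthonormal and $\mathcal B\subset\RR^m$ is a Borel set. Put $X_t=(w_0(U(t)^*h_i))_{i\le m}$, so that $\nu_t(\mathcal A)=\EE_\mu[f\,\mathbf 1_{\mathcal B}(X_t)]$. Under $\mu$, the vector $((w_0(e_j))_{j\le n},X_t)$ is a centered Gaussian with covariance $1+R_t$, where
\[
\|R_t\|_{\HS}\le\delta(t):=\|p_\Lambda(U(t)U(t)^*-1)p_\Lambda\|_{\HS}+\Big(2\sum_{j\le n}\|p_\Lambda U(t)e_j\|_\hh^2\Big)^{1/2}.
\]
The number $\delta(t)$ does not depend on $\mathcal A$, and it tends to zero by \eqref{localcov} and the strong convergence of $p_\Lambda U(t)$. Once $\delta(t)\le1/2$, the entropy of this Gaussian relative to the standard one is
\[
\tfrac12\Tr\big(R_t-\log(1+R_t)\big)\le\tfrac12\delta(t)^2 .
\]
By Pinsker's inequality, the two densities differ by at most $\delta(t)$ in $L^1$. Therefore
\[
\big|\EE_\mu[f_n\mathbf 1_{\mathcal B}(X_t)]-\EE_\mu[f_n]\,\mu(\mathcal A)\big|\le\|F\|_{L^\infty}\delta(t),
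\]
and so $|\nu_t(\mathcal A)-\mu(\mathcal A)|\le2\eta+\|F\|_{L^\infty}\delta(t)$. The cylinder events form an algebra that generates $\mathcal F_\Lambda$, so this bound holds for all $\mathcal A\in\mathcal F_\Lambda$. Letting $t\to\infty$ and then $\eta\to0$ proves \eqref{main:return}. \qed

\appendix
\section{Proof of Theorem \ref{thm:Penrose}}\label{sec:Penrose}

Fix $\kappa=|k|>0$. For $\Re z>0$, both $z$ and
\[
z_1=z+\frac2{z+i\kappa}+\frac2{z-i\kappa}=z\Big(1+\frac4{z^2+\kappa^2}\Big)
\]
have positive real part. With principal square roots, $Z=\sqrt z\sqrt{z_1}$ is therefore analytic and $\Re Z>0$. Let $\chi_*$ denote the right hand side of the formula for $\chi$ in \eqref{chi}. The denominator in that formula has real part at least $2$, so
\begin{equation}\label{chistar}
\Re\chi_*>0,\qquad|\chi_*|\le\frac1{8\pi}.
\end{equation}

We compute the boundary values of $\Im\chi_*$ at $z=i\tau$, $\tau>0$. If $\kappa<\tau<\sqrt{\kappa^2+4}$, then $Z$ is real and $\Im\chi_*=0$. If $\tau<\kappa$ or $\tau>\sqrt{\kappa^2+4}$, then $Z=i\tau\beta$ with $\beta$ as in \eqref{spm}, and
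\[
\Im\chi_*=-\frac1{16\pi\kappa}\log\frac{4+(\tau\beta+\kappa)^2}{4+(\tau\beta-\kappa)^2}.
\]
Since $(\kappa^2-\tau^2)(\beta^2-1)=4$, we have the identity
\[
4+(\tau\beta\pm\kappa)^2=(\tau\pm\kappa\beta)^2 .
\]
Comparing with \eqref{spm}, we find $\Im\chi_*(i\tau)=-\pi\tau s(\tau,k)$ for almost every $\tau>0$. Both sides are odd, so the same holds for $\tau<0$.

The function $\Im\chi_*$ is bounded and harmonic, and hence it is the Poisson integral of $-\pi\tau s$. By \eqref{def:D}, so is $\Im\chi$. Thus $\chi-\chi_*$ is constant. Both functions tend to zero as $z\to+\infty$ along the real axis, the first by dominated convergence. This proves $\chi=\chi_*$.

By \eqref{chistar}, we have $|D|\ge\Re D\ge1$ for $\lambda\ge0$, and $|D|\ge1+\lambda/8\pi$ for $-8\pi<\lambda<0$. On the positive real axis, $\chi$ is real and continuous, with limits $\chi_0(k)$ at $0$ and $0$ at infinity. Also $\chi_0(k)\to1/8\pi$ as $k\to0$. Hence $\inf|D|=0$ when $\lambda=-8\pi$. When $\lambda<-8\pi$ and $k$ is small, $D(\cdot,k)$ changes sign on $(0,\infty)$. \qed

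\section{Proof of Lemma \ref{lem:entropy}}\label{sec:entropy}

Write $H=H(\nu|\mu)$. We use the entropy inequality $\EE_\nu\Phi\le H+\log\EE_\mu e^\Phi$, which holds when $\Phi\ge0$ or $\Phi\in L^1(\nu)$. The choice $\Phi=w_0(h)^2/4$ with $\|h\|_\hh=1$ gives $\EE_\nu w_0(h)^2\le4H+2\log2$. The second moment is thus a bounded nonnegative operator $1+Q_0$. It has trivial kernel, since $w_0(h)\ne0$ almost surely for $h\ne0$.

Let $p$ be an orthogonal projection of finite rank. Let $h_j$ be an orthonormal basis of its range that diagonalizes $p(1+Q_0)p$, with eigenvalues $\gamma_j>0$. The choice $\Phi=\frac12\sum_j(1-\gamma_j^{-1})w_0(h_j)^2$ gives
\[
\sum_j(\gamma_j-1-\log\gamma_j)\le2H .
\]
By \eqref{coercive}, $\|pQ_0p\|_{\HS}\le2\sqrt H+4H$. Since $p$ is arbitrary, $Q_0\in\HS$ and it satisfies the same bound. Finally, $1+Q_0$ is invertible by the Fredholm alternative. \qed

\begin{thebibliography}{99}

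\bibitem{AS} G. Aarts and J. Smit. Classical approximation for time-dependent quantum field theory: diagrammatic analysis for hot scalar fields. \textit{Nuclear Phys. B}, 511, 1998.

\bibitem{Ball} J. M. Ball. Strongly continuous semigroups, weak solutions, and the variation of constants formula. \textit{Proc. Amer. Math. Soc.}, 63, 1977.

\bibitem{BHS} A. Borie, S. Hadama, and J. Sabin. Scattering for the positive density Hartree equation. arXiv:2504.19552.

\bibitem{BDNY} B. Bringmann, Y. Deng, A. R. Nahmod, and H. Yue. Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation. \textit{Invent. Math.}, 236, 2024.

\bibitem{CHP} T. Chen, Y. Hong, and N. Pavlovi\'c. On the scattering problem for infinitely many fermions in dimensions $d\ge3$ at positive temperature. \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35, 2018.

\bibitem{CK} M. Christ and A. Kiselev. Maximal functions associated to filtrations. \textit{J. Funct. Anal.}, 179, 2001.

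\bibitem{CdS} C. Collot and A.-S. de Suzzoni. Stability of steady states for Hartree and Schr\"odinger equations for infinitely many particles. \textit{Ann. H. Lebesgue}, 5, 2022.

\bibitem{CHKM} F. Cooper, S. Habib, Y. Kluger, and E. Mottola. Nonequilibrium dynamics of symmetry breaking in $\lambda\Phi^4$ theory. \textit{Phys. Rev. D}, 55, 1997.

\bibitem{Czernik} A. Czernik. Uniqueness of invariant measures for mean-field stochastic damped wave and heat equations. arXiv:2611.19914.

\bibitem{CLL} A. Czernik, R. Liu, and S. Liu. On the Smoluchowski--Kramers approximation for the hyperbolic $O(N)$ linear sigma model and its mean-field limit. arXiv:2606.15214.

\bibitem{DKKS} T. V. Dudnikova, A. I. Komech, E. A. Kopylova, and Yu. M. Suhov. On convergence to equilibrium distribution, I. The Klein--Gordon equation with mixing. \textit{Comm. Math. Phys.}, 225, 2002.

\bibitem{Hadama} S. Hadama. Asymptotic stability of a wide class of steady states for the Hartree equation for random fields. arXiv:2303.02907.

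\bibitem{JP} V. Jak\v{s}i\'c and C.-A. Pillet. Ergodic properties of classical dissipative systems I. \textit{Acta Math.}, 181, 1998.

\bibitem{LS1} M. Lewin and J. Sabin. The Hartree equation for infinitely many particles I. Well-posedness theory. \textit{Comm. Math. Phys.}, 334, 2015.

\bibitem{LS2} M. Lewin and J. Sabin. The Hartree equation for infinitely many particles II. Dispersion and scattering in 2D. \textit{Anal. PDE}, 7, 2014.

\bibitem{LLO} R. Liu, S. Liu, and T. Oh. Hyperbolic $O(N)$ linear sigma model and its mean-field limit. arXiv:2511.21950.

\bibitem{NS} K. Nakanishi and W. Schlag. \textit{Invariant Manifolds and Dispersive Hamiltonian Evolution Equations}. European Mathematical Society, 2011.

\bibitem{Shatah} J. Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \textit{Comm. Pure Appl. Math.}, 38, 1985.

\bibitem{SSZZ} H. Shen, S. A. Smith, R. Zhu, and X. Zhu. Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization. \textit{Ann. Probab.}, 50, 2022.

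\bibitem{SZZ} H. Shen, R. Zhu, and X. Zhu. Large $N$ limit of the $O(N)$ linear sigma model in 3D. \textit{Comm. Math. Phys.}, 394, 2022.

\bibitem{Tolomeo} L. Tolomeo. Ergodicity for the hyperbolic $P(\Phi)_2$-model. Preprint, 2023.

\bibitem{Volkov} D. M. Volkov. \"Uber eine Klasse von L\"osungen der Diracschen Gleichung. \textit{Z. Phys.}, 94, 1935.

\bibitem{You} C. You. Phase mixing estimates for the nonlinear Hartree equation of infinite rank. arXiv:2408.15972.

\end{thebibliography}

\end{document}
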